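\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Hel}{\mathsf{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\alg}{\mbox{\sc Sampled-Greedy}}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{cl}[theo]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{obs}[theo]{Observation}

\begin{document}
\title{\bf On the Complexity of Approximate Matching\\ using Few Rounds of Interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Dobzinski, Nisan and Oren [STOC'14] studied how well $n$ unit-demand bidders can be matched to $n$ items when the bidders post short messages for only $k$ rounds. They gave a protocol with approximation ratio $\Oh(n^{1/(k+1)})$. Lower bounds were then proved by Alon et al.\ [FOCS'15] and by Braverman and Oshman [FOCS'17]. Recently, Mehra, Mukhopadhyay and Shah [arXiv'26] proved a lower bound of $\Omega(n^{1/(2k)}/k)$ for the special case of demand queries. The correct exponent remained unknown for every $k\geq 2$, both for demand queries and for general messages.

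In this work, we determine the exponent in both models for every constant $k$. The optimal ratio is $n^{1/\rho_k\pm o(1)}$, where $\rho_k$ is given by an explicit recursion. We have $\rho_2=4$, $\rho_3=17/3$, and $\kappa k\leq\rho_k\leq\kappa(k+1)$ for a constant $\kappa\approx1.74$. So, for $k\geq3$, neither of the two earlier exponents is correct. We also find the exponent when each bidder may post $n^{\delta}$ bits per round. The lower bound builds on an idea that Bishnu, Ghosh and Mishra used for triangle counting with emptiness queries: a dense random background limits how many hidden vertices a query can touch.
\end{abstract}

\section{Introduction}\label{sec:intro}

To understand how much interaction a market needs for reaching an efficient allocation, Dobzinski, Nisan and Oren~\cite{DNO} considered the following version of bipartite matching. The graph $G=(L,R,E)$ has a set $L$ of $n$ \emph{bidders} and a set $R$ of $n$ \emph{items}. A bidder $v$ knows only the set $\Gamma(v)$ of items adjacent to her. We write $\mu(G)$ for the size of a maximum matching. There are two standard ways of accessing such a graph.

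\begin{defi}[Blackboard protocol~\cite{DNO,ANRW}]\label{defi:prot}
In each of $k$ rounds, all bidders simultaneously post (possibly empty) messages on a blackboard. The message of $v$ depends on $\Gamma(v)$, the messages of earlier rounds, and shared random coins. Then a referee, who sees the board and the coins, outputs disjoint bidder--item pairs. The \emph{value} of the output is the number of these pairs that are edges. The protocol has \emph{cost} $C$ if, for each outcome of the coins, the final board can be encoded in $C$ bits. It has \emph{ratio} $\alpha$ if its expected value is at least $\mu(G)/\alpha$ for every $G$.
\end{defi}

\begin{defi}[Demand query~\cite{Nisan}]
Given a bidder $v$ and an ordering of $R$, a demand query returns the first item of $\Gamma(v)$ in that ordering, if there is one. A $k$-round algorithm asks its queries in $k$ batches.
\end{defi}

A $k$-round algorithm with $q$ demand queries per round gives a $k$-round protocol of cost $\Oh(kq\log n)$. The protocol of Dobzinski et al.\ is of this kind. In each round, every unmatched bidder names a random unmatched neighbor, and the requests are served greedily. This achieves ratio $\Oh(n^{1/(k+1)})$, and they showed that the exponent is optimal for $k=1$. Alon, Nisan, Raz and Weinstein~\cite{ANRW} gave the first lower bound for more rounds. Braverman and Oshman~\cite{BO} proved that a near-optimal matching needs $\Omega(\log n/\log\log n)$ rounds at near-linear cost. Mehra, Mukhopadhyay and Shah~\cite{MMS} obtained a much better exponent than that of~\cite{ANRW} for demand queries, and settled the deterministic version of that model up to logarithmic factors. Table~\ref{table:results} lists the randomized bounds.

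\begin{table}[thb]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{||c||c|c|c|c|c||}
\hline\hline
Work & Model & Bound & $k=2$ & $k=3$ & Constant $k$\\
\hline\hline
\cite{DNO} & demand queries & upper & $1/3$ & $1/4$ & $1/(k+1)$\\ \hline
\cite{ANRW} & blackboard & lower & $1/125$ & $1/625$ & $1/5^{k+1}$\\ \hline
\cite{MMS} & demand queries & lower & $1/4$ & $1/6$ & $1/(2k)$\\
\hline\hline
This work & demand queries & upper & $1/4$ & $3/17$ & $1/\rho_k$\\ \hline
This work & blackboard & lower & $1/4$ & $3/17$ & $1/\rho_k$\\
\hline\hline
\end{tabular}
\caption{The exponent of $n$ in the approximation ratio, for $k$ rounds and $n^{1+o(1)}$ queries or bits. Upper bounds for demand queries and lower bounds for the blackboard hold in both models.}
\label{table:results}
\end{table}

\subsection{The open questions left by Dobzinski et al.~\cite{DNO} and Mehra et al.~\cite{MMS}}

\begin{description}
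\item[Q1] What is the best ratio of a $k$-round blackboard protocol with short messages? In particular, is the exponent $1/(k+1)$ of~\cite{DNO} optimal?
\item[Q2] With $n^{1+\delta}$ demand queries per round, the exponent lies between $\frac{1-k\delta}{2k}$ and $\frac{1-k\delta}{k+1}$~\cite{MMS}. What is its value?
\end{description}

\paragraph*{A discussion of the questions.}
Mehra et al.\ showed that the analysis of the greedy protocol is tight. They noted that closing the gap needs either a stronger lower bound, or an algorithm that exploits correlations between the queries of different bidders. It turns out that both are needed. We answer Q1 and Q2, up to factors of $n^{o(1)}$, for every constant $k$ and every $0\leq\delta<1/k$. We do not treat growing $k$, or budgets of fewer than $n$ queries per round.

\subsection{The exponent, our main results and their consequences}

The answer is described by the following recursion. Its meaning is explained in Section~\ref{ssec:lb-overview}.

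\begin{defi}[Ladder]\label{defi:ladder}
Fix an integer $k\geq1$ and a real $h>0$. Let $F_h(0)=0$. For an integer $c\geq1$, a \emph{ladder for $c$} consists of integers $c_1,\ldots,c_k\in\{0,\ldots,c-1\}$ and reals $x_1,\ldots,x_{k+1}$ such that
\[
x_r\geq F_h(c_r)\qquad\mbox{and}\qquad x_{r+1}\geq x_r+h+c-c_r\qquad\mbox{for } r=1,\ldots,k.
\]
The pairs $(c_r,x_r)$ are its \emph{rungs}, and $F_h(c)$ is the least possible value of $x_{k+1}$. Equivalently,
\begin{equation}\label{eqn:F}
F_h(c)=\min_{0\leq c_1,\ldots,c_k<c}\ \max_{1\leq r\leq k}\Big(F_h(c_r)+\sum_{s=r}^k(h+c-c_s)\Big).
\end{equation}
For $a>0$ and $0\leq\delta<1/k$, and with $N$ ranging over the positive integers, let
\[
D_k(a,\delta)=\inf_{N}\ \frac aN\,F_{N(1+\delta/a)}(N)\qquad\mbox{and}\qquad e_k(\delta)=\sup\{a: D_k(a,\delta)<1\}.
\]
In particular, $e_k(0)=1/\rho_k$, where $\rho_k=\inf_N F_N(N)/N$.
\end{defi}

Our two main results follow. In both, $k$ and $\delta\in[0,1/k)$ are constants. Their formal versions are Theorems~\ref{theo:lb} and~\ref{theo:ub}, read together with Proposition~\ref{pro:values}~(i).

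\begin{theo}[{\bf Lower bound (informal statement)}]\label{theo:lb-inf}
Every $k$-round blackboard protocol of cost $n^{1+\delta+o(1)}$ has ratio at least $n^{e_k(\delta)-o(1)}$.
\end{theo}

\begin{theo}[{\bf Upper bound (informal statement)}]\label{theo:ub-inf}
For every constant $\varepsilon>0$, there is a $k$-round algorithm that asks each bidder $\Oh(n^\delta)$ demand queries and, with probability $1-o(1)$, finds a matching of size at least $\mu(G)/n^{e_k(\delta)+\varepsilon}$.
\end{theo}

\begin{pro}[{\bf Values of the exponent}]\label{pro:values}
\leavevmode
\begin{enumerate}
\item[(i)] We have $0<e_k(\delta)\leq1$. Also, $D_k(a,\delta)<1$ if $a<e_k(\delta)$, and $D_k(a,\delta)>1$ if $a>e_k(\delta)$.
\item[(ii)] If $\delta\geq(k-2)/k^2$, then $e_k(\delta)=(1-k\delta)/(2k)$. In particular, $\rho_1=2$ and $\rho_2=4$.
\item[(iii)] We have $\rho_3=17/3$, and $\rho_k<2k$ for every $k\geq3$.
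\item[(iv)] Let $\xi_1,\xi_2,\ldots$ be independent, with $\pr(\xi_i>t)=1/(1+t)$ for $t\geq0$. Then, for every $k$,
\[
\kappa k\leq\rho_k\leq\kappa(k+1),\qquad\mbox{where}\quad\kappa=1+\sum_{j\geq1}\pr(\xi_1+\cdots+\xi_j\leq1)\approx1.74.
\]
\end{enumerate}
\end{pro}

As $\kappa>3/2$, we have $\rho_k>k+1$ for all $k\geq2$. So the protocol of~\cite{DNO} can be improved by a polynomial factor as soon as there is a second round. Our lower bound improves the known exponent for all $k\geq2$ on the blackboard, and for all $k\geq3$ even for demand queries. Since the two theorems match, arbitrary messages give the same exponent as demand queries. It also makes no difference whether the budget is imposed on each bidder or only on the total.

\subsection{Notations}
The constants in $\Oh(\cdot)$ and $\Omega(\cdot)$ may depend on $k$, $\delta$ and $a$, and $n$ is taken to be sufficiently large. Mutual information $I(\cdot\,;\cdot)$ is measured in nats. For distributions $P$ and $Q$ on a finite set, $\Hel(P,Q)=\frac12\sum_m(\sqrt{P(m)}-\sqrt{Q(m)})^2\in[0,1]$ is the \emph{squared} Hellinger distance. Both proofs fix a constant integer $N$ and use the parameters
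\begin{equation}\label{eqn:param}
K=n^{a/N},\qquad\alpha=n^a=K^N,\qquad h=N(1+\delta/a),\qquad\mbox{so that}\quad K^h=\alpha n^\delta .
\end{equation}

\subsection{Paper organization}
Section~\ref{sec:overview} explains the ideas and their sources. Sections~\ref{sec:lb} and~\ref{sec:ub} prove the lower and the upper bound. Proposition~\ref{pro:values} is proved in Appendix~\ref{sec:values}, and Appendix~\ref{sec:prob} collects the facts about Hellinger distance that we use.

\section{Technical overview}\label{sec:overview}
This section gives intuition only. The proofs do not depend on it.

\subsection{Overview of the lower bound (Theorem~\ref{theo:lb-inf})}\label{ssec:lb-overview}
Bishnu, Ghosh and Mishra~\cite{BGM} proved a lower bound for counting triangles with emptiness queries by hiding a set of vertices in a dense random background. A query containing many vertex pairs almost surely contains a background edge. Hence every query can be replaced by a short one, and a short query rarely touches a hidden vertex.

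Let us apply this to demand queries. Suppose that a $\pi$ fraction of the items form a background of density $p$, that is, each of them is adjacent to each bidder with probability $p$. While the algorithm cannot recognize these items, a query is stopped by one of them after scanning about $1/(\pi p)$ items. In a round of $n^{1+\delta}$ queries, an average item is therefore tested against $n^\delta/(\pi p)$ bidders. An item of a smaller density $p'$ shows an edge with probability about
\begin{equation}\label{eqn:intuition}
\frac{p'}{p}\cdot\frac{n^\delta}{\pi}.
\end{equation}
After this round the background may be recognized, so $k$ rounds need $k$ backgrounds of decreasing density. The hard instance of Mehra et al.~\cite{MMS} has this form. Each of their backgrounds has $n/\alpha$ items, so that it cannot supply a large matching by itself.

By~\eqref{eqn:intuition}, a larger background hides better. We can afford one with $K^c n/\alpha$ items if it is hidden too, so that only a $K^{-c}$ fraction of its items is ever matched. For this it needs its own $k$ backgrounds. If the $r$-th of them has $K^{c_r}n/\alpha$ items and density $K^{-x_r}$, then~\eqref{eqn:intuition} is at most $K^{-c}$ exactly when $x_{r+1}\geq x_r+h+c-c_r$. This is the definition of a ladder. Thus a constant fraction of all items can be hidden at density $K^{-F_h(N)}$. These items contain a linear matching if that density is at least $1/n$.

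A general message does not scan a list of items. So we replace the event that bidder $i$ tests item $j$ by the squared Hellinger distance between her messages with and without the edge $ij$. Lemma~\ref{lem:step} shows that~\eqref{eqn:intuition} survives this change. Splitting the information cost among coordinates and comparing it with Hellinger distance is the method of Bar-Yossef et al.~\cite{BJKS}. Braverman and Oshman~\cite{BO} used information cost per coordinate to prove round lower bounds on the blackboard.

\subsection{Overview of the upper bound (Theorem~\ref{theo:ub-inf})}
We run the greedy protocol of~\cite{DNO} on nested random subsets $R=R_0\supseteq R_1\supseteq\cdots$ of the items, where $R_c$ has a $K^{-c}$ fraction of them, and keep the best matching. A smaller subset has fewer items to offer, but each of them gets more requests.

Suppose that every run finds fewer than $n/\alpha$ edges. The analysis of~\cite{DNO,MMS} shows that the number of unmatched neighbors of a typical bidder drops by a factor of $K^h$ per round. Our gain comes from comparing two runs $c'<c$. Only a $K^{c'-c}$ fraction of the items matched in run $c'$ lie in $R_c$, so run $c$ uses them up faster. Hence the drop in run $c$ is $K^{h+c-c'}$ per round, until it catches up with the final state of run $c'$. These inequalities say that the degrees of a typical bidder form a ladder. This is why the same recursion appears in both bounds.

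\section{Lower bound for blackboard protocols}\label{sec:lb}

\begin{theo}[{\bf Main lower bound}]\label{theo:lb}
Let $k$, $\delta$ and $a$ be constants with $D_k(a,\delta)<1$, and let $\Lambda=\Lambda(n)\geq1$. Every $k$-round protocol of cost at most $\Lambda n^{1+\delta}$ has ratio $\Omega(n^a/\Lambda)$.
\end{theo}

We define a distribution $\cD$ on graphs with $\E[\mu(G)]=\Omega(n)$ (Observation~\ref{obs:opt}). The theorem then follows by applying the next lemma to each outcome of the coins.

\begin{lem}[{\bf Deterministic protocols have small value on $\cD$}]\label{lem:value}
Every deterministic $k$-round protocol of cost at most $\Lambda n^{1+\delta}$ has expected value $\Oh(\Lambda n/\alpha)$ on $G\sim\cD$.
\end{lem}

\subsection{The hard distribution and its properties}
Choose $N$ such that $\frac aNF_h(N)<1$, with the parameters as in~\eqref{eqn:param}, and write $F=F_h$. Then $K^{F(N)}\leq n$. For each $c\in\{1,\ldots,N\}$, fix a ladder for $c$ with $x_{k+1}=F(c)$. Let $\cT$ be the set of all rungs of these ladders, together with the pair $(N,F(N))$. We call the members of $\cT$ \emph{classes}. There are at most $kN+1$ of them, and each class $(c,x)$ satisfies $x\geq F(c)\geq0$. Put $p_0=4^{-k-1}$, and for $t=(c,x)\in\cT$ let
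\[
\pi_t=K^{c-N}/|\cT|\qquad\mbox{and}\qquad p_t=p_0K^{-x}.
\]

\begin{description}
\item[$\cD$:] A graph is generated in two steps.
\begin{itemize}
\item Each item independently receives class $t$ with probability $\pi_t$. With the remaining probability it receives a dummy class and stays isolated.
\item Each item of class $t\in\cT$ is joined to each bidder independently with probability $p_t$.
\end{itemize}
\end{description}

\begin{obs}[{\bf The optimum is large}]\label{obs:opt}
For $G\sim\cD$, we have $\E[\mu(G)]=\Omega(n)$.
\end{obs}
\begin{proof}
Keep only the edges at items of class $(N,F(N))$. Their density is at least $p_0/n$, so we can thin them at random to density exactly $p_0/n$. A given pair is an isolated edge of the resulting graph with probability at least $\frac1{|\cT|}\cdot\frac{p_0}n(1-p_0/n)^{2n}\geq\frac{p_0}{2n|\cT|}$. The isolated edges form a matching.
\end{proof}

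\subsection{The protocol as seen from one item}\label{ssec:one}
Fix a deterministic protocol, an item $j$, and the classes $\sigma$ of all other items. Let $X_i$ indicate whether bidder $i$ is adjacent to $j$, and let $Y_i=\Gamma(i)\setminus\{j\}$. Given $\sigma$, the sets $Y_i$ are independent of each other and of $X=(X_i)_{i\in L}$. For $p\in(0,1)$, let $\pr_p$ and $\E_p$ refer to the experiment in which the $X_i$ are independent bits of mean $p$. Thus $\pr_{p_t}$ is $\cD$ conditioned on $\sigma$ and on $j$ having class $t$. Let $\Pi$ be the final board, let $P_p^r$ be the law of the board after $r$ rounds, and let $I(p)$ be $I(X;\Pi)$ under $\pr_p$.

Let $\tau$ be a possible board after some number of rounds. Whether the input of bidder $i$ agrees with her messages in $\tau$ depends on $(X_i,Y_i)$ alone. Let $A_i^b$ be the probability, over $Y_i$, that $(b,Y_i)$ agrees with them. Then
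\[
\pr_p(\tau)=\prod_i\big(pA_i^1+(1-p)A_i^0\big).
\]
So the set of possible boards does not depend on $p$. Given $\tau$, the pairs $(X_i,Y_i)$ are still independent, and
\begin{equation}\label{eqn:post}
u_i(p):=\pr_p(X_i=1\mid\tau)=\frac{pA_i^1}{pA_i^1+(1-p)A_i^0}.
\end{equation}
Let $Q_i^b$ be the law of the next message of $i$, given $\tau$ and $X_i=b$. It does not depend on $p$. If $A_i^b=0$, we put $Q_i^b=Q_i^{1-b}$. Given $\tau$, the next messages are independent, and that of $i$ has law $(1-u_i(p))Q_i^0+u_i(p)Q_i^1$.

\begin{defi}[{\bf Exposure of an item}]
With $\tau$ the board after $s-1$ rounds, let
\[
Z_s(p)=\sum_{i\in L}u_i(p)\,\Hel(Q_i^0,Q_i^1).
\]
The \emph{exposure} after $r$ rounds is $\psi_r(p)=\sum_{s=1}^r\E_p[\min\{1,Z_s(p)\}]$. In particular, $\psi_0(p)=0$.
\end{defi}

Exposure plays the role of the probability that an edge at $j$ has been touched. Note that $Z_s(p)$ is determined \emph{before} round $s$. We need two lemmas, which are proved in Section~\ref{ssec:two}.

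\begin{lem}[{\bf An item with small exposure is rarely matched}]\label{lem:guess}
Let $0<p\leq p_0$. Under $\pr_p$, the referee pairs $j$ with one of its neighbors with probability at most $8\psi_k(p)+4^kp$.
\end{lem}

\begin{lem}[{\bf A denser class hides a sparser one for one more round}]\label{lem:step}
Let $0<p'\leq p\leq p_0$ and $0\leq r<k$. Then
\[
\psi_{r+1}(p')\leq32k^2\,\psi_r(p)+4\,\frac{p'}{p}\,I(p).
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:value}]
Let $\bar\psi_r(p)$ and $\bar I(p)$ be the averages of $\psi_r(p)$ and $I(p)$ over a uniformly random $j$ and over $\sigma$ drawn as in $\cD$. The two lemmas are linear, so they hold for these averages too.

Given the classes of all items, the neighborhoods of the $n$ items are independent. Hence their conditional mutual informations with $\Pi$ add up to at most the entropy of $\Pi$, which is at most $\Lambda n^{1+\delta}$. As the class of $j$ is independent of $\sigma$, this says that $\sum_{t}\pi_t\bar I(p_t)\leq\Lambda n^\delta$. By~\eqref{eqn:param},
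\begin{equation}\label{eqn:budget}
\bar I(p_t)\leq\Lambda|\cT|K^{h-c}\qquad\mbox{for every class }t=(c,x).
\end{equation}

Fix a class $t=(c,x)$. We show that its items contribute $\Oh(\Lambda n/\alpha)$ to the expected value. If $c=0$, the expected number of such items is already at most $n/\alpha$. So let $c\geq1$, let $t_r=(c_r,x_r)$ be the rungs of the ladder fixed for $c$, and put $t_{k+1}=t$. As $x\geq F(c)=x_{k+1}$, we have $p_{t_{r+1}}/p_{t_r}\leq K^{-(h+c-c_r)}\leq1$ for $r=1,\ldots,k$. Lemma~\ref{lem:step} and~\eqref{eqn:budget} give
\[
\bar\psi_r(p_{t_{r+1}})\leq32k^2\,\bar\psi_{r-1}(p_{t_r})+4\Lambda|\cT|K^{-c}\qquad(r=1,\ldots,k).
\]
Hence $\bar\psi_k(p_t)=\Oh(\Lambda K^{-c})$. Also $p_t\leq K^{-c}$, because $x\geq F(c)\geq h\geq c$. By Lemma~\ref{lem:guess}, the contribution of class $t$ is at most $n\pi_t\cdot\Oh(\Lambda K^{-c})=\Oh(\Lambda nK^{-N})$. Summing over the $\Oh(1)$ classes proves the lemma.
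\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:guess} and~\ref{lem:step}}\label{ssec:two}
We keep $j$ and $\sigma$ fixed. Call a message $m$ of bidder $i$ \emph{revealing} if $Q_i^1(m)>4Q_i^0(m)$. Let $\cB_r$ be the bad event that some bidder with $X_i=1$ posts a revealing message in the first $r$ rounds.

\begin{cl}[{\bf The bad event is rare}]\label{clm:bad}
We have $\pr_p(\cB_r)\leq8\psi_r(p)$. If $\cB_r$ does not occur, then every bidder with $X_i=1$ has $u_i(p)\leq4^sp$ after $s$ rounds, for all $s\leq r$.
\end{cl}
\begin{proof}
Condition on the board before round $s$. By Lemma~\ref{lem:hel}~(iv), the probability that $X_i=1$ and $i$ posts a revealing message in round $s$ is at most $8u_i(p)\Hel(Q_i^0,Q_i^1)$. So this happens for some $i$ with probability at most $8\min\{1,Z_s(p)\}$. Summing over $s$ gives the first statement.

By Bayes' rule, a message $m$ changes the posterior from $u$ to $uQ_i^1(m)/(uQ_i^1(m)+(1-u)Q_i^0(m))$. If $m$ is not revealing, the denominator is at least $Q_i^1(m)/4$, and so the new posterior is at most $4u$.
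\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:guess}]
The bidder $i$ paired with $j$, if any, is determined by the final board. Hence the probability that $X_i=1$ while her final posterior is at most $4^kp$ is at most $4^kp$. If $X_i=1$ and her posterior is larger, then $\cB_k$ occurs. Now use Claim~\ref{clm:bad}.
\end{proof}

\begin{cl}[{\bf Posteriors stay small}]\label{clm:post}
Let $p\leq p_0$ and $0\leq s\leq r\leq k$. Under $\pr_p$, the probability that some bidder has $u_i(p)>1/2$ after $s$ rounds is at most $16\psi_r(p)$.
\end{cl}
\begin{proof}
Condition on a board after $s$ rounds at which some bidder $i$ has $u_i(p)>1/2$. Then $X_i=1$ with probability more than $1/2$. As $4^sp\leq1/4$, in that case $\cB_r$ occurs. So such boards have total probability at most $2\pr_p(\cB_r)$.
\end{proof}

\begin{cl}[{\bf An item with small exposure looks like any sparser item}]\label{clm:close}
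If $0<p'\leq p<1$, then $\Hel(P_p^r,P_{p'}^r)\leq r\psi_r(p)$.
\end{cl}
\begin{proof}
Fix a board after $s-1$ rounds and a bidder $i$. Write $u=u_i(p)$ and $u'=u_i(p')$, so that $u'\leq u$ by~\eqref{eqn:post}. The two laws of her next message are mixtures of $(Q_i^0,Q_i^1,Q_i^1)$ and of $(Q_i^0,Q_i^0,Q_i^1)$ with the same weights $(1-u,\,u-u',\,u')$. By joint convexity, their squared Hellinger distance is at most $u\Hel(Q_i^0,Q_i^1)$. By subadditivity, the two conditional laws of the whole of round $s$ have squared distance at most $\min\{1,Z_s(p)\}$.

Let $P'$ be the law obtained by drawing $s-1$ rounds from $\pr_p$, and then round $s$ from its conditional law under $\pr_{p'}$. Then
\[
\Hel(P_p^s,P')\leq\E_p[\min\{1,Z_s(p)\}]\qquad\mbox{and}\qquad\Hel(P',P_{p'}^s)=\Hel(P_p^{s-1},P_{p'}^{s-1}).
\]
The triangle inequality gives $\Hel(P_p^r,P_{p'}^r)^{1/2}\leq\sum_{s\leq r}\E_p[\min\{1,Z_s(p)\}]^{1/2}$. The claim follows by the Cauchy--Schwarz inequality.
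\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Fix $s\leq r+1$ and let $f_s=\min\{1,Z_s(p')\}$. This is a function of the first $r$ rounds. So Lemma~\ref{lem:hel}~(ii) and Claim~\ref{clm:close} give
\begin{equation}\label{eqn:change}
\E_{p'}[f_s]\leq2\,\E_p[f_s]+4r\psi_r(p).
\end{equation}
Call a board $\tau$ after $s-1$ rounds \emph{good} if $u_i(p)\leq1/2$ for all $i$. At a good board,~\eqref{eqn:post} gives
\[
u_i(p')\leq\frac{u_i(p')}{1-u_i(p')}=\frac{p'(1-p)}{p(1-p')}\cdot\frac{u_i(p)}{1-u_i(p)}\leq\frac{2p'}{p}\,u_i(p),
\]
and hence $f_s\leq(2p'/p)Z_s(p)$. Let $M_s=(M_{s,i})_{i\in L}$ be the messages of round $s$. Given $\tau$, the pairs $(X_i,M_{s,i})$ are independent. So, at a good board and under $\pr_p$, Lemma~\ref{lem:hel}~(iii) gives
\[
Z_s(p)\leq\sum_iI(X_i;M_{s,i}\mid\tau)=I(X;M_s\mid\tau).
\]
At the other boards we use $f_s\leq1$ and Claim~\ref{clm:post}. Together,
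\[
\E_p[f_s]\leq16\psi_r(p)+\frac{2p'}{p}\,I(X;M_s\mid M_1,\ldots,M_{s-1}).
\]
Substitute this in~\eqref{eqn:change} and sum over $s\leq r+1$. By the chain rule, the information terms add up to at most $I(p)$. The coefficient of $\psi_r(p)$ is $(r+1)(32+4r)\leq32k^2$.
\end{proof}

\section{Upper bound using demand queries}\label{sec:ub}

\begin{theo}[{\bf Upper bound matching Theorem~\ref{theo:lb}}]\label{theo:ub}
Let $k$, $\delta$ and $a$ be constants with $D_k(a,\delta)>1$. Algorithm \alg{} uses $k$ rounds and asks each bidder $\Oh(n^\delta)$ demand queries. For every graph $G$, with probability $1-\Oh(1/\log n)$, it returns a matching of size at least $\mu(G)/n^a$.
\end{theo}

\subsection{Algorithm \alg{} and the proof set up}
Choose $N\geq2$ such that $(1-1/N)D_k(a,\delta)>1$. Take $K$, $\alpha$ and $h$ from~\eqref{eqn:param}, and let $\ell=\lceil n^\delta\rceil$. Replacing $h$ by $h-1$ multiplies each term $h+c-c_s$ in~\eqref{eqn:F} by at least $1-1/N$. By induction on $c$, we get $F_{h-1}(c)\geq(1-1/N)F_h(c)$. Therefore,
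\begin{equation}\label{eqn:choice}
F_{h-1}(N)>N/a=\log_Kn ,
\end{equation}
where both sides are constants.

The algorithm gives each item an independent uniform label in $[0,1]$. For $c=0,\ldots,N-1$, let $R_c$ be the set of items with label at most $K^{-c}$. It executes $N$ \emph{runs} in parallel, and run $c$ builds its own matching between $L$ and $R_c$. Each round of run $c$ has two steps.
\begin{enumerate}
\item[(1)] Let $U\subseteq R_c$ be the set of items still unmatched in this run. For each bidder $v$, draw $\ell$ fresh uniformly random orderings of $R$. The \emph{list} of $v$ has one entry for each ordering, namely the first item of $\Gamma(v)\cap U$ in it. The entry is blank if $\Gamma(v)\cap U=\emptyset$. An entry costs one demand query, in which $U$ is moved to the front of the ordering.
\item[(2)] Without further queries, give the bidders turns in a fixed order. In her turn, an unmatched bidder is matched to the first item on her list that is still free, if there is one.
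\end{enumerate}
After $k$ rounds, the algorithm returns the largest of the $N$ matchings. Each bidder is asked $kN\ell=\Oh(n^\delta)$ queries.

Write $\mu=\mu(G)$. Run $0$ finds an edge whenever $G$ has one, so we may assume that $\mu>\alpha$. Let $m=\lceil\mu/\alpha\rceil\leq2\mu/\alpha$. For the analysis, we \emph{freeze} a run once its matching has $m$ edges, and add nothing to it afterwards. We say that the algorithm \emph{fails} if no run freezes. It suffices to bound the probability of failure.

Let $(v^*,j^*)$ be a uniformly random edge of a fixed maximum matching, chosen independently of the algorithm. Let $d_{c,r}$ be the number of neighbors of $v^*$ in $R_c$ that are unmatched after $r$ rounds of run $c$. Define $y_{c,r}$ by
\[
K^cd_{c,r}=nK^{-y_{c,r}},
\]
with $y_{c,r}=\infty$ if $d_{c,r}=0$. Note that $y_{c,r}$ is nondecreasing in $r$. Put $\lambda=\ln n$ and $\eta=\log_K(4\lambda^2)=o(1)$. The theorem follows from the next two lemmas.

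\begin{lem}[{\bf Degrees of a typical bidder}]\label{lem:deg}
Outside an event of probability $\Oh(1/\lambda)$, if the algorithm fails, then the following hold for all $0\leq c<N$ and $1\leq r\leq k$.
\begin{enumerate}
\item[(i)] $y_{c,r}\geq y_{c,r-1}+h-\eta$;
\item[(ii)] $y_{c,r}\geq\min\{y_{c,r-1}+h+c-c',\ y_{c',k}\}-\eta$ for all $0\leq c'<c$;
\item[(iii)] $y_{c,0}\geq N-\eta$;
\item[(iv)] $y_{N-1,k-1}+h\leq\log_Kn+1+\eta$.
\end{enumerate}
\end{lem}

\begin{lem}[{\bf The degrees form ladders}]\label{lem:ladder}
Suppose that (i), (ii) and (iii) hold, and that $(k+2)\eta\leq1$. Then, for all $0\leq c<N$,
\[
y_{c,k-1}+h\geq F_{h-1}(c+1)+N-c-k\eta .
\]
\end{lem}

\begin{proof}[Proof of Theorem~\ref{theo:ub}]
Suppose that the algorithm fails and the exceptional event of Lemma~\ref{lem:deg} does not occur. Lemma~\ref{lem:ladder} with $c=N-1$, together with (iv), gives $F_{h-1}(N)\leq\log_Kn+(k+1)\eta$. For large $n$, this contradicts~\eqref{eqn:choice}. So the algorithm fails with probability $\Oh(1/\lambda)$.
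\end{proof}

\subsection{Proof of Lemma~\ref{lem:deg}}
We exclude a constant number of events, each of probability $\Oh(1/\lambda)$. None of these probabilities is conditioned on failure. The first event is that $v^*$ is matched in some run. It has probability at most $Nm/\mu\leq2N/\alpha$.

\paragraph*{Parts (i) and (ii).}
Let $W_{c'}$ be the set of items matched by the end of run $c'$. Run $c'$ depends only on $R_{c'}$ and its own orderings. Given these, each item of $R_{c'}$ lies in $R_c$ with probability $K^{c'-c}$, for $c>c'$. Hence $\E|W_{c'}\cap R_c|\leq mK^{c'-c}$. For the same reason, by Markov's inequality, we may assume that
\begin{equation}\label{eqn:outside}
|(\Gamma(v^*)\cap R_c)\setminus W_{c'}|\leq\lambda K^{c'-c}d_{c',k}.
\end{equation}

Consider the turn of a bidder $v$ in round $r$ of run $c$. Condition on the labels, on the orderings of the other runs, and on the orderings used in earlier turns of run $c$. Let $\theta_v$ be the conditional probability that $v$ gets matched in this turn. Let $\theta_v^{c'}$ be the conditional probability that she gets matched in this turn to an item of $W_{c'}$. As a run has at most $m$ edges and matches each item at most once,
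\[
\E\Big[\sum_v\theta_v\Big]\leq m\qquad\mbox{and}\qquad\E\Big[\sum_v\theta_v^{c'}\Big]\leq\E|W_{c'}\cap R_c|\leq mK^{c'-c}.
\]
Now $v^*$ is uniform on $\mu$ bidders and $m/\mu\leq2/\alpha$. So, by Markov's inequality, we may assume that
\begin{equation}\label{eqn:theta}
\theta_{v^*}\leq\lambda/\alpha\qquad\mbox{and}\qquad\theta_{v^*}^{c'}\leq\lambda K^{c'-c}/\alpha
\end{equation}
for all $r$, all $c$ and all $c'<c$.

Suppose that the algorithm fails. Then at this turn $v^*$ is unmatched and the run is not frozen. Let $d=d_{c,r-1}$. Let $\varphi$ be the number of her neighbors in $R_c$ that are free at her turn, and let $\varphi'$ be the number of those that lie in $W_{c'}$. We have $d_{c,r}\leq\varphi\leq d$, so there is nothing to prove if $\varphi=0$. Otherwise, her entries are independent and uniform on $d$ items, and
\[
\theta_{v^*}=1-(1-\varphi/d)^\ell\geq\tfrac12\min\{1,\ell\varphi/d\}.
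\]
As $\theta_{v^*}<1/2$ by~\eqref{eqn:theta}, we get $\theta_{v^*}\geq\ell\varphi/(2d)$. Her first free entry is uniform on her free neighbors, so $\theta_{v^*}^{c'}=\theta_{v^*}\varphi'/\varphi\geq\ell\varphi'/(2d)$. Using~\eqref{eqn:theta} and $\alpha\ell\geq K^h$,
\[
d_{c,r}\leq\varphi\leq2\lambda K^{-h}d\qquad\mbox{and}\qquad\varphi'\leq2\lambda K^{-(h+c-c')}d .
\]
The first inequality gives (i). A neighbor counted by $d_{c,r}$ is counted either by $\varphi'$ or by the left side of~\eqref{eqn:outside}. Hence
\[
K^cd_{c,r}\leq2\lambda K^{-(h+c-c')}\cdot K^cd_{c,r-1}+\lambda K^{c'}d_{c',k},
\]
which gives (ii).

\paragraph*{Part (iii).}
The degree of $v^*$ is $d_{0,0}\leq m+d_{0,1}\leq2n/\alpha+2\lambda K^{-h}n\leq4\lambda n/\alpha$. By Markov's inequality, we may assume that $d_{c,0}\leq\lambda K^{-c}d_{0,0}$ for all $c$. So $K^cd_{c,0}\leq4\lambda^2nK^{-N}$.

\paragraph*{Part (iv).}
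Consider an \emph{extended run}. It uses the same orderings and the same freezing rule as run $N-1$, but its item set is $R_{N-1}\cup\{j^*\}$. For fixed $j^*$, it is distributed as run $N-1$ conditioned on $j^*\in R_{N-1}$. Hence it matches $j^*$ with probability at most $K^{N-1}m/\mu\leq2/K$. We exclude this event.

Then the two runs match exactly the same pairs, by induction on the turns. Indeed, a list in the extended run is obtained from the corresponding list in run $N-1$ by overwriting some entries with $j^*$. The item $j^*$ is always free and is never taken. So, whenever a list is used, either it does not contain $j^*$, or an entry before its first occurrence is taken. In both cases the turn ends in the same way in the two runs.

Let $d'$ be the number of unmatched neighbors of $v^*$ in $R_{N-1}\setminus\{j^*\}$ at the start of round $k$ of the extended run. We also exclude the event that, at this time, $j^*$ is free, $d'<\ell/\lambda$, and $j^*$ is missing from the new list of $v^*$. Given the first two conditions, the third has probability $(1-\frac1{d'+1})^\ell$. This is $0$ if $d'=0$, and at most $e^{-\ell/(2d')}\leq e^{-\lambda/2}$ otherwise.

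Suppose that the algorithm fails. Then the extended run is never frozen, and it leaves both $v^*$ and $j^*$ unmatched. So $j^*$ is missing from the list of $v^*$ in round $k$. Therefore $d_{N-1,k-1}\geq d'\geq\ell/\lambda\geq K^{h-N}/\lambda$. That is, $K^{N-1}d_{N-1,k-1}\geq K^{h-1}/\lambda$, which gives (iv).\qed

\subsection{Proof of Lemma~\ref{lem:ladder}}
Write $F'=F_{h-1}$. Fix $c$, and assume the statement for all smaller values. We may assume that $y_{c,k-1}$ is finite, and then so are $y_{c,0},\ldots,y_{c,k-1}$. For $r=1,\ldots,k$, let $c_r$ be the smallest $c'\in\{0,\ldots,c-1\}$ such that
\[
y_{c',k}-\eta>y_{c,r-1},
\]
and let $c_r=c$ if there is no such $c'$. Put
\[
x_r=y_{c,r-1}-N+c_r\quad(1\leq r\leq k),\qquad x_{k+1}=x_k+h+c-c_k=y_{c,k-1}+h-N+c .
\]

First, we show that $x_r\geq F'(c_r)-\eta$. If $c_r=0$, this follows from (iii). If $c_r\geq1$, we use the choice of $c_r$, then (i), and then the induction hypothesis for $c_r-1$:
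\[
y_{c,r-1}\geq y_{c_r-1,k}-\eta\geq y_{c_r-1,k-1}+h-2\eta\geq F'(c_r)+N-c_r+1-(k+2)\eta .
\]
So $x_r\geq F'(c_r)$ in this case.

Next, for $1\leq r<k$, we have $y_{c,r}\geq y_{c,r-1}+h+c-c_{r+1}-\eta$. If $c_{r+1}=c$, this is (i). Otherwise it is (ii) with $c'=c_{r+1}$, because the choice of $c_{r+1}$ rules out the second term of the minimum. In other words, $x_{r+1}\geq x_r+h+c-c_r-\eta$.

Adding these inequalities, we get, for every $r\leq k$,
\[
x_{k+1}\geq F'(c_r)+\sum_{s=r}^k\big((h-1)+(c+1)-c_s\big)-k\eta .
\]
All $c_s$ are smaller than $c+1$. So $x_{k+1}\geq F'(c+1)-k\eta$ by~\eqref{eqn:F}, as required.\qed

\section{Conclusion}
We determined the exponent of the best approximation ratio for bipartite matching, for any constant number of rounds and $n^{1+\delta}$ bits or demand queries with $0\leq\delta<1/k$. Our bounds match up to factors of $n^{o(1)}$, and we have not tried to optimize the dependence on $k$. Tight bounds for growing $k$, and for fewer than $n$ queries per round, remain open. It would also be interesting to know whether ladders help for bidders with subadditive valuations, where the bounds of~\cite{DNO} and~\cite{Assadi} leave a similar gap in the exponent.

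\begin{thebibliography}{ANRW15}
\bibitem[ANRW15]{ANRW} N.~Alon, N.~Nisan, R.~Raz and O.~Weinstein. Welfare maximization with limited interaction. In \emph{FOCS}, 2015.
\bibitem[Ass17]{Assadi} S.~Assadi. Combinatorial auctions do need modest interaction. In \emph{EC}, 2017.
\bibitem[BGM21]{BGM} A.~Bishnu, A.~Ghosh and G.~Mishra. On the complexity of triangle counting using emptiness queries. arXiv:2110.03836, 2021.
\bibitem[BJKS04]{BJKS} Z.~Bar-Yossef, T.~S.~Jayram, R.~Kumar and D.~Sivakumar. An information statistics approach to data stream and communication complexity. \emph{J.~Comput.\ Syst.\ Sci.}, 68(4):702--732, 2004.
\bibitem[BO17]{BO} M.~Braverman and R.~Oshman. A rounds vs.\ communication tradeoff for multi-party set disjointness. In \emph{FOCS}, 2017.
\bibitem[DNO14]{DNO} S.~Dobzinski, N.~Nisan and S.~Oren. Economic efficiency requires interaction. In \emph{STOC}, 2014.
\bibitem[MMS26]{MMS} S.~Mehra, S.~Mukhopadhyay and V.~Shah. Bipartite matching with few rounds of demand queries. arXiv:2610.18777, 2026.
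\bibitem[Nis21]{Nisan} N.~Nisan. The demand query model for bipartite matching. In \emph{SODA}, 2021.
\end{thebibliography}

\appendix
\section{Missing proofs from Section~\ref{sec:intro}}\label{sec:values}
We prove the four parts of Proposition~\ref{pro:values}. Taking $c_1=\cdots=c_k=0$ in~\eqref{eqn:F} shows that
\begin{equation}\label{eqn:zero}
F_h(c)\leq k(h+c).
\end{equation}

\begin{proof}[Proof of (i)]
By~\eqref{eqn:zero} and $F_h(N)\geq h$, we have $a\leq D_k(a,\delta)\leq k(2a+\delta)$. So $0<e_k(\delta)\leq1$. For $h=N(1+\delta/a)$, the numbers $\frac aNF_h(c)$ satisfy~\eqref{eqn:F} with the terms $h+c-c_s$ replaced by $a+\delta+(c-c_s)a/N$. For $c\leq N$, increasing $a$ to $a'$ multiplies each such term by at least $1+\frac{a'-a}{2a+\delta}$. By induction on $c$, the same holds for $\frac aNF_h(c)$, and hence for $D_k(a,\delta)$. So $D_k$ is strictly increasing in $a$, and (i) follows.
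\end{proof}

\begin{proof}[Proof of (ii)]
Let $h\geq(k-1)N$. We show by induction that $F_h(c)=k(h+c)$ for $1\leq c\leq N$. The all-zero choice in~\eqref{eqn:F} has exactly this value. A choice with some $c_r>0$ has value at least
\[
k(h+c_r)+h+c-c_r\geq kh+h+c\geq k(h+c).
\]
Now take $a=(1-k\delta)/(2k)$. The assumption $\delta\geq(k-2)/k^2$ is equivalent to $1+\delta/a\geq k-1$. Hence $D_k(a,\delta)=k(2a+\delta)=1$, and $e_k(\delta)=a$ by (i).
\end{proof}

For the last two parts, we have $h=N$, and we rescale. For $c\in\{0,\frac1N,\ldots,1\}$, let $f(c)=F_N(Nc)/N$. The ladder conditions become $c_r<c$, $x_r\geq f(c_r)$ and $x_{r+1}\geq x_r+1+c-c_r$. The number $\rho_k$ is the infimum of $f(1)$ over $N$.

\begin{proof}[Proof of (iii)]
Let $k\geq3$ and $N=k$. By~\eqref{eqn:zero}, $f(1/k)\leq k+1$. The choice $(c_1,\ldots,c_k)=(0,\ldots,0,1/k)$ gives
\[
f(1)\leq\max\{2k-1/k,\ k+3-1/k\}=2k-1/k .
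\]
So $\rho_k<2k$ and $\rho_3\leq17/3$.

Now let $k=3$, and let $N$ be arbitrary. We show by induction that $f(c)\geq g(c):=\min\{3+3c,\ (10+7c)/3\}$ for $c>0$. As $g(1)=17/3$, this is enough. On $[0,1]$ we have $3+c\leq g(c)\leq5+c$. Also, $g(c)\geq4+c$ for $c\geq1/2$, and $g(c)=3+3c$ for $c\leq1/2$. Take a ladder for $c$. If $c_r>0$ for some $r\leq2$, then $x_4\geq g(c_r)+(1+c-c_r)+1\geq5+c$. Otherwise, we use $x_4\geq3+3c-c_3$ and consider three cases.
\begin{itemize}
\item If $c_3=0$, then $x_4\geq3+3c$.
\item If $c_3\geq1/2$, then $x_4\geq g(c_3)+1+c-c_3\geq5+c$.
\item If $0<c_3<1/2$, then $x_4\geq g(c_3)+1+c-c_3=4+c+2c_3$. Adding twice the inequality $x_4\geq3+3c-c_3$ gives $3x_4\geq10+7c$.
\end{itemize}
In every case, $x_4\geq g(c)$.
\end{proof}

\begin{proof}[Proof of (iv)]
Let $S_0=0$, $S_j=\xi_1+\cdots+\xi_j$, and $V(t)=\sum_{j\geq0}\pr(S_j\leq t)$. As $\pr(S_j\leq1)\leq2^{-j}$, the function $V$ is continuous and strictly increasing on $[0,1]$, with $V(0)=1$ and $V(1)=\kappa$. Almost surely, exactly one $j$ satisfies $S_j\leq c<S_{j+1}$. Summing the probabilities of these events gives
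\begin{equation}\label{eqn:renewal}
\int_{[0,c]}\frac{dV(t)}{1+c-t}=1,
\end{equation}
where $dV$ includes a unit mass at $0$.

Fix $c\in(0,1]$ and a real $w>0$. Let $\gamma(x)$ be the least $t\in[0,c]$ with $wV(t)\geq x$, and let $\gamma(x)=c$ if $x>wV(c)$. Put
\[
\Phi(x)=\int_0^x\frac{dz}{1+c-\gamma(z)} .
\]
Then $\gamma$ is nondecreasing and $\Phi$ is strictly increasing. The map $\gamma$ sends Lebesgue measure on $[0,wV(c)]$ to the measure $w\,dV$ on $[0,c]$. So $\Phi(wV(c))=w$ by~\eqref{eqn:renewal}.

For the lower bound, take $w=k$. We show by induction that $f(c)\geq kV(c)$ for $c>0$. In any ladder for $c$, we have $\gamma(x_r)\geq c_r$. This is trivial if $c_r=0$, and otherwise it follows from $x_r\geq f(c_r)\geq kV(c_r)$. Hence
\[
\Phi(x_{r+1})-\Phi(x_r)\geq\frac{x_{r+1}-x_r}{1+c-c_r}\geq1 .
\]
So $\Phi(x_{k+1})\geq k$, that is, $x_{k+1}\geq kV(c)$. Taking $c=1$ gives $\rho_k\geq\kappa k$.

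For the upper bound, take $w=k+1+k/N$. We show by induction that $f(c)\leq wV(c)$ for $c>0$. Let $x_1=0$, $c_r=\lfloor N\gamma(x_r)\rfloor/N$ and $x_{r+1}=x_r+1+c-c_r$. Then
\[
\Phi(x_{r+1})-\Phi(x_r)\leq\frac{1+c-c_r}{1+c-\gamma(x_{r+1})}\leq1+\gamma(x_{r+1})-\gamma(x_r)+\frac1N .
\]
Summing over $r$ gives $\Phi(x_{k+1})\leq w$, that is, $x_{k+1}\leq wV(c)$. It remains to check that we have built a ladder. For $r\leq k$, we have $x_r<wV(c)$, and so $c_r\leq\gamma(x_r)<c$. If $c_r>0$, the induction hypothesis gives $f(c_r)\leq wV(c_r)\leq wV(\gamma(x_r))=x_r$. If $c_r=0$, then $f(c_r)=0\leq x_r$. Taking $c=1$ and letting $N\to\infty$ gives $\rho_k\leq\kappa(k+1)$.
\end{proof}

\section{Some probability results}\label{sec:prob}
The following facts are standard; see~\cite{BJKS} for the use of Hellinger distance in communication complexity.

\begin{lem}[Properties of the squared Hellinger distance]\label{lem:hel}
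\leavevmode
\begin{enumerate}
\item[(i)] $\sqrt{\Hel}$ is a metric, $\Hel$ is jointly convex, and $\Hel(\prod_iP_i,\prod_iQ_i)\leq\sum_i\Hel(P_i,Q_i)$. The Kullback--Leibler divergence satisfies $\mathrm{KL}(P\|Q)\geq2\Hel(P,Q)$.
\item[(ii)] If $f$ takes values in $[0,1]$, then $\E_Q[f]\leq2\,\E_P[f]+4\Hel(P,Q)$.
\item[(iii)] Let $X$ be a bit of mean $u\leq1/2$, and let $M$ have law $Q^b$ given $X=b$. Then $I(X;M)\geq u\Hel(Q^0,Q^1)$.
\item[(iv)] $Q^1(\{m:Q^1(m)>4Q^0(m)\})\leq8\Hel(Q^0,Q^1)$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) is textbook material. For (ii), multiply the inequality $Q(m)\leq2P(m)+2(\sqrt{Q(m)}-\sqrt{P(m)})^2$ by $f(m)$ and sum over $m$. For (iii), let $Q$ be the law of $M$. By (i),
\[
I(X;M)=(1-u)\mathrm{KL}(Q^0\|Q)+u\,\mathrm{KL}(Q^1\|Q)\geq2u\big(\Hel(Q^0,Q)+\Hel(Q^1,Q)\big)\geq u\Hel(Q^0,Q^1).
\]
For (iv), every $m$ in the given set satisfies $Q^1(m)\leq4(\sqrt{Q^1(m)}-\sqrt{Q^0(m)})^2$. Summing over these $m$ gives the bound.
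\end{proof}

\end{document}
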